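\documentclass{article}
\usepackage{amssymb,amsmath}
\newtheorem{teo}{Theorem}
\newtheorem{df}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Gaussian masks and the plunge region of time-frequency localization operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The conjectured sharp bound for the number of intermediate eigenvalues of a time-frequency
localization operator is proved in every dimension. If one of the two sets has a $C^1$ boundary,
the bound is refined to an asymptotic formula that is uniform down to subexponentially small
thresholds. Widom's two-term formula, including the area law for the entanglement entropy, is
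proved for all bounded sets of finite perimeter.
\end{abstract}

\section{Introduction}

The spectral theory of simultaneous localization in time and frequency goes back to Slepian, Landau,
and Pollak. Let $A,B\subset\R^d$ be bounded sets, let $P_{cA}$ be the restriction to $cA$, and let
$Q_B$ be the restriction of the Fourier transform to $B$. For large $c$, about $c^d|A||B|$
eigenvalues of $S=P_{cA}Q_BP_{cA}$ are close to $1$, and most of the others are close to $0$.

Our subject is the transition between these two groups, called the plunge region. Its size is the
number $N_\varepsilon$ of eigenvalues in $(\varepsilon,1-\varepsilon)$. We write
$L=\max\{1,\log(1/\varepsilon)\}$.

For two intervals and a fixed $\varepsilon$, the asymptotics of $N_\varepsilon$ were found by Landau
and Widom \cite{LW}. A uniform bound of order $L\log c$ is given in \cite{KRD}. For $d\ge2$, bounds
of the form $c^{d-1}$ times higher powers of $L$ and $\log c$ are obtained in \cite{IM,MRS,HIM}.
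Sobolev \cite{So14} proved Schatten estimates of order $c^{d-1}\log c$ for Lipschitz domains, with
constants depending on the Schatten exponent. The best general result known to us is due to Kulikov
and Dam Larsen \cite{KL}. For boundaries of finite upper Minkowski content and $L=O(c)$, they bound
$N_\varepsilon$ by $Cc^{d-1}L\log^2(2+c/L)$. They remove the square when one of the sets is a finite
union of parallelepipeds, and they conjecture that it can always be removed.

A related question concerns $\tr f(S)$ for a fixed function $f$. Widom \cite{W82} conjectured a
two-term formula and proved it for a half-space \cite{W90}. Gioev and Klich \cite{GK} observed that
it predicts the entanglement entropy of free fermions. Sobolev proved the formula for smooth
\cite{So13} and piecewise smooth \cite{So15} domains, and the entropy of such domains is computed in
\cite{LSS}. Order estimates for rough sets appear in \cite{G}. We also recall an announcement by
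Fournais, Seiringer, and Solovej on sets of finite perimeter. We could not consult it, and we claim
no priority for the case of polynomial $f$.

Our starting point is the construction of periodic Parseval frames by Lebedeva and Prestin
\cite{LP}. Their masks are quotients of consecutive Gaussians. On the relevant frequencies, the
squared modulus of the Fourier coefficients of each wavelet is then a difference of two Gaussians.
The levels add up exactly by telescoping, and each level keeps Gaussian localization in both
variables. We apply this device to the kernel of $Q_B$.

The main result is Theorem \ref{bound}, which proves the conjecture of \cite{KL}:
$$
N_\varepsilon\le C\,c^{d-1}L\log(2+c/L)\qquad\text{for } L=O(c).
$$
Theorem \ref{uniform} goes further and finds the exact constant in the whole range $L=o(c)$, if one
boundary is $C^1$. Theorem \ref{widom} gives Widom's formula for sets of finite perimeter, and in
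Section \ref{disc} we show that this hypothesis is necessary.

Some other ingredients are borrowed. Gaussian telescoping is also familiar from Littlewood--Paley
theory. Summation of dyadic pieces in Schatten quasi-norms is used in \cite{So14}, and the reduction
of a flat boundary to one-dimensional slices comes from \cite{W90}. The lower bound in Lemma
\ref{line} is Berezin's convexity argument.

\section{Notations and auxiliary results}

We put $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$ and denote by $m(D)$ the Fourier multiplier
with symbol $m$. Let $P_X$ be multiplication by $1_X$, and let $Q_Y=1_Y(D)$. The kernel of $Q_Y$ is
$q_Y(x-y)$, where $q_Y(z)=\int_Ye^{2\pi iz\cdot\xi}d\xi$.

Throughout, $A$ and $B$ are bounded sets of positive measure, $c\ge2$, and
$$
\Omega=cA,\qquad S=P_\Omega Q_BP_\Omega,\qquad H=P_{\Omega^c}Q_BP_\Omega .
$$
Since $H^*H=S-S^2$, the singular values of $H$ are $\sqrt{\lambda(1-\lambda)}$, where $\lambda$ runs
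over the eigenvalues of $S$. The Fourier transform and a dilation show that replacing $(A,B)$ by
$(B,-A)$ does not change the nonzero eigenvalues.

The symbol $\dist$ refers to the maximum norm. Let $\cD_r$ be the standard grid of half-open cubes
of side $r$, and let $\cC(Y,r)$ be the number of its cubes that meet $Y$. Comparing each cube with
the nearest cube that meets $Y$, we get, for $\kappa>0$,
\begin{equation}\label{grid}
\sum_{I\in\cD_r}e^{-\kappa\dist(I,Y)^2/r^2}\le C_{d,\kappa}\,\cC(Y,r).
\end{equation}

\begin{df}
A bounded measurable set $E$ is \texttt{regular} if $\cC(\partial E,r)\le Cr^{1-d}$ for $0<r\le1$.
Equivalently, $\partial E$ has finite upper Minkowski content.
\end{df}

Lipschitz domains are regular, and regular sets have finite perimeter.

Let $s_n(T)$ be the singular values of $T$, and let $\|T\|_p^p=\sum_ns_n(T)^p$. For a function $v$,
put $\|v\|_{(p)}^p=\sum_{I\in\cD_1}\|v\|_{L_2(I)}^p$.

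\begin{teo}[\cite{R}; \cite{Si}, Theorem 4.5]\label{schatten}
(i) If $0<p\le1$, then $\|\sum_jT_j\|_p^p\le\sum_j\|T_j\|_p^p$.

(ii) If $1\le p\le2$, then $\|v(x)m(D)\|_p\le C\|v\|_{(p)}\|m\|_{(p)}$.
\end{teo}

For a set $E$ of finite perimeter, we write $\nabla1_E=-n_E\sigma_E$. Here $\sigma_E$ is the surface
measure on the reduced boundary and $n_E$ is the outer normal. The mass of $\sigma_E$ is $\Per E$.

\begin{teo}[\cite{AFP}, Chapter 3]\label{bv}
Let $d\ge2$ and let $E$ be a bounded set of finite perimeter.

(i) $|E\triangle(E+h)|\le|h|\Per E$.

(ii) $\min\{|I\cap E|,|I\setminus E|\}^{1-1/d}\le C_d\,\sigma_E(I)$ for every open cube $I$.

(iii) For $\sigma_E$-almost every $x$, the sets $s(E-x)$ converge locally in measure to
$\{y:y\cdot n_E(x)<0\}$ as $s\to\infty$.

(iv) Let $n$ be a unit vector. Almost every line parallel to $n$ meets $E$, up to a null set, in
finitely many intervals. The integral over $n^\perp$ of the number of their endpoints is
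$\int|n\cdot n_E|\,d\sigma_E$.
\end{teo}

\begin{df}
\texttt{The Widom coefficient} of two sets of finite perimeter is
$$
\cW(A,B)=\iint|n_A\cdot n_B|\,d\sigma_A\,d\sigma_B .
$$
\end{df}

\begin{teo}[\cite{So13}]\label{sob}
Let $d\ge2$, let $A,B$ be bounded domains with $C^\infty$ boundaries, and let $f$ be a polynomial
with $f(0)=f(1)=0$. Then
\begin{equation}\label{W}
\lim_{c\to\infty}\frac{\tr f(S)}{c^{d-1}\log c}
=\frac{\cW(A,B)}{4\pi^2}\int_0^1\frac{f(t)}{t(1-t)}\,dt .
\end{equation}
\end{teo}

\section{Main results}

For $L\ge1$ we abbreviate $\langle T\rangle:=\|T\|_{1/L}^{1/L}$. This quantity is subadditive, it
is additive on orthogonal sums, and it does not increase when $T$ is multiplied by a contraction.

\begin{teo}\label{bound}
Let $d\ge1$, and let $A,B$ be regular. Then, for all $c\ge2$ and $L\ge1$,
\begin{equation}\label{main}
\langle H\rangle\le C_{A,B}\,L\,(c+L)^{d-1}\log(2+c/L).
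\end{equation}
If $0<\varepsilon<1/2$ and $L=\max\{1,\log(1/\varepsilon)\}$, then
$N_\varepsilon\le e\langle H\rangle$.
\end{teo}

\begin{teo}\label{widom}
Let $d\ge2$, and let $f$ be Riemann integrable on $[0,1]$ with $f(0)=f(1)=0$. Then (\ref{W}) holds
in each of the following cases:

(a) $A,B$ have finite perimeter and $|f(t)|\le C(t(1-t))^\gamma$ for some $\gamma>1-1/d$;

(b) $A,B$ are regular and $|f(t)|\le C|\log(t(1-t))|^{-\gamma}$ for some $\gamma>d$.
\end{teo}

\begin{teo}\label{uniform}
Let $d\ge2$, let $A$ be a $C^1$ domain, and let $B$ be regular. Put $L=\log(1/\varepsilon)$. Then,
uniformly for $0<\varepsilon\le1/4$ as $c/L\to\infty$,
$$
N_\varepsilon=\Bigl(\frac{\cW(A,B)}{2\pi^2}+o(1)\Bigr)\,c^{d-1}
\log\frac{1-\varepsilon}{\varepsilon}\,\log\frac cL .
$$
\end{teo}

\begin{rem}
Case (a) of Theorem \ref{widom} contains $f=1_{(\varepsilon,1-\varepsilon)}$. It also contains
$f(t)=-t\log t-(1-t)\log(1-t)$, for which the limit is $\cW(A,B)/12$. Case (b) contains all R\'enyi
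entropies. Since $\cW(A,B)>0$, the order in (\ref{main}) is attained for every regular pair when
$\varepsilon$ is fixed. For the pairs in Theorem \ref{uniform}, it is attained for all $L=o(c)$.
\end{rem}

The proofs rest on five lemmas. Fix $L\ge1$. For $\ell>0$, let \texttt{the Gaussian mask}
$M_\ell=b_\ell(D)$ be the operator with kernel
$$
q_B(z)\,e^{-\pi L|z|^2/\ell^2},\qquad z=x-y,
$$
and let $M_\infty=Q_B$. Define \texttt{the levels} by
$$
\ell_j=2^jL,\qquad V_0=M_{\ell_0},\qquad V_j=M_{\ell_j}-M_{\ell_{j-1}}\quad(j\ge1).
$$

\begin{lem}\label{gauss}
Put $h=L/\ell$. For every $\xi$, every measurable set $X$, and every cube $I$ parallel to the axes,
\begin{gather*}
|1_B(\xi)-b_\ell(\xi)|\le d\,e^{-\pi L\dist(\xi,\partial B)^2/h^2},\qquad
|b_\ell(\xi)|\le d\,e^{-\pi L\dist(\xi,B)^2/h^2},\\
\|P_XM_\ell P_I\|\le2d\,e^{-\pi L\dist(X,I)^2/\ell^2}.
\end{gather*}
\end{lem}

\noindent\textbf{Proof.}
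Put $t=\ell/\sqrt L$, so that $t^2=L/h^2$. The function $b_\ell$ is the convolution of $1_B$ with
the probability density $t^de^{-\pi t^2|\xi|^2}$. The mass of this density outside
$(-\delta,\delta)^d$ is at most $de^{-\pi t^2\delta^2}$. This gives the first two estimates.

For real $\eta$, the operator $e^{2\pi\eta x_i}M_\ell e^{-2\pi\eta x_i}$ has the kernel
$$
e^{\pi t^2\eta^2}q_B(z)\,e^{-\pi|z-t^2\eta e_i|^2/t^2}.
$$
The Fourier transform of the last factor has $L_1$ norm $1$, so the norm of this operator is at most
$e^{\pi t^2\eta^2}$. Taking $\eta=\delta/t^2$, we obtain
$$
\|P_{\{x_i\ge a+\delta\}}M_\ell P_{\{x_i\le a\}}\|
\le e^{-2\pi\eta\delta+\pi t^2\eta^2}=e^{-\pi\delta^2/t^2}.
$$
The same holds with the two half-spaces exchanged. For $\delta=\dist(X,I)>0$, the set $X$ is covered
by $2d$ such half-spaces at distance $\delta$ from $I$. \hfill$\Box$

\begin{lem}\label{cell}
Let $I,I'$ be cubes parallel to the axes, with sides $\ell$ and $L/\ell$. Then
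$\|Q_{I'}P_I\|_p^p\le(17L)^d$ for $p\ge1/(2L)$.
\end{lem}

\noindent\textbf{Proof.}
The operator is a tensor product of contractions, so we may take $d=1$ and $p=1/(2L)$. After
centering the intervals, we have the kernel $e^{-2\pi ix\xi}$ on a rectangle of area $L$, on which
$|2\pi x\xi|\le\pi L/2$. Its Taylor polynomial of degree $n-1$ has rank at most $n$. Hence
$$
s_{n+1}\le\sqrt L\,(\pi L/2)^n/n!\le\sqrt L\,e^{-n}\qquad\text{for } n\ge12L .
$$
Therefore $\sum s_n^p\le12L+1+L^{1/(4L)}(1+2L)\le17L$. \hfill$\Box$

\begin{lem}\label{level}
Put $Y_0=B$ and $Y_j=\partial B$ for $j\ge1$. For measurable sets $X,X'$ with $X$ bounded, and for
$\ell<\ell'\le\infty$,
\begin{gather}
\langle P_{X'}V_jP_X\rangle\le C_dL^d\,\cC(Y_j,L/\ell_j)
\sum_{I\in\cD_{\ell_j},\ I\cap X\ne\emptyset}e^{-\dist(I,X')^2/\ell_j^2},\label{lev}\\
\langle(M_{\ell'}-M_\ell)P_X\rangle\le C_dL^d\,\cC(\partial B,L/\ell)\,\cC(X,\ell).\label{thin}
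\end{gather}
\end{lem}

\noindent\textbf{Proof.}
Let $I\in\cD_\ell$, $h=L/\ell$, and $p\in\{1/(2L),1/L\}$. Suppose that
$|m(\xi)|\le2d\,e^{-\pi L\dist(\xi,Y)^2/(4h^2)}$. By Theorem \ref{schatten}(i), Lemma \ref{cell},
and (\ref{grid}),
\begin{equation}\label{one}
\|m(D)P_I\|_p^p\le(17L)^d\sum_{I'\in\cD_h}\sup_{I'}|m|^p\le C_dL^d\,\cC(Y,h).
\end{equation}
By Lemma \ref{gauss}, this applies to $M_{\ell'}-M_\ell$ with $Y=\partial B$. Summing over the cubes
that meet $X$ gives (\ref{thin}).

It also applies to $V_j$ with $\ell=\ell_j$ and $Y=Y_j$. Put $T_I=P_{X'}V_jP_{X\cap I}$ and
$p=1/(2L)$. Each $s_n(T_I)$ is at most $\|T_I\|$ and at most $s_n(V_jP_I)$. Hence
$$
\langle T_I\rangle\le\|T_I\|^p\,\|V_jP_I\|_p^p .
$$
Lemma \ref{gauss} gives $\|T_I\|^p\le4d\,e^{-\dist(I,X')^2/\ell_j^2}$. Now use (\ref{one}) and sum
over $I$. \hfill$\Box$

\medskip

The next lemma is used for Theorem \ref{widom}. There the Schatten exponent $p_d:=2-2/d$ is fixed,
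and compactly supported masks suffice. Choose $\eta,u\in C_c^\infty(\R^d)$ as follows. The function
$\eta$ equals $1$ for $|z|\le1$ and $0$ for $|z|\ge2$. The function $u$ is a probability density
supported in the unit ball. Put
$$
\psi(z)=\eta(z)-\eta(2z),\qquad u_\delta=\delta^{-d}u(\cdot/\delta),\qquad
U_{x,\omega}f(y)=e^{2\pi i\omega\cdot y}f(y-x).
$$

\begin{lem}\label{scale}
Let $d\ge2$ and $0<\delta\le1$. Let $E,F$ be bounded sets of finite perimeter. Put
$m=1_F*\widehat\psi$ and $a=1_E*u_\delta$.

(i) If $v$ is a Schwartz function with $\int v=1$, then
$\|1_E-1_E*v\|_{(p_d)}^{p_d}\le C_v\Per E$.

(ii) There are trace class operators $R_\delta(n,\nu)$, bilinear in $n,\nu$ and independent of
$E,F$, such that
$$
[m(D),a]=\iint U_{x,\omega}R_\delta(n_E(x),n_F(\omega))U_{x,\omega}^*\,d\sigma_E(x)\,d\sigma_F(\omega).
$$

(iii) We have
$$
\|[m(D),1_E-a]\|_2^2\le C\delta\Per E\Per F,\qquad
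\|[m(D),1_E]\|_{p_d}^{p_d}\le C\Per E\Per F .
$$
\end{lem}

\noindent\textbf{Proof.}
(i) Let $|h|\le1$ and $I\in\cD_1$, and let $I^*$ be the concentric open cube of side $3$. Then
$$
|I\cap(E\triangle(E+h))|\le2\min\{|I^*\cap E|,|I^*\setminus E|\}.
$$
Since $p_d/2=1-1/d$, Theorem \ref{bv}(ii) gives $\|1_E-1_{E+h}\|_{(p_d)}^{p_d}\le C\Per E$.
Translations are uniformly bounded in the norm $\|\cdot\|_{(p_d)}$. Hence
$\|1_E-1_{E+h}\|_{(p_d)}\le C(1+|h|)(\Per E)^{1/p_d}$ for all $h$. It remains to integrate against
$|v(h)|\,dh$.

(ii) Put $\theta(z)=z\psi(z)/(2\pi i|z|^2)$, which is smooth and compactly supported. By the
divergence theorem, the kernel of $m(D)$ is
\begin{equation}\label{div}
q_F(z)\psi(z)=\int n_F(\omega)\cdot\theta(z)\,e^{2\pi iz\cdot\omega}\,d\sigma_F(\omega).
\end{equation}
With $z=y-y'$, we also have
$$
a(y')-a(y)=\int(n_E(x)\cdot z)\int_0^1u_\delta(y'-x+\tau z)\,d\tau\,d\sigma_E(x).
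$$
The kernel of $[m(D),a]$ is the product of these two expressions. So we take for $R_\delta(n,\nu)$
the operator with kernel
$$
(\nu\cdot\theta(z))\,(n\cdot z)\int_0^1u_\delta(y'+\tau z)\,d\tau .
$$
This kernel belongs to $C_c^\infty(\R^{2d})$, so the operator is of trace class.

(iii) By (\ref{div}), $\|m\|_{(1)}\le C\Per F$. Also $\|m\|_\infty\le\|\widehat\psi\|_{L_1}$. Hence
$\|m\|_{(p)}^p\le C\Per F$ for $1\le p\le2$. Theorem \ref{bv}(i) gives
$\|1_E-a\|_{L_2}^2\le\delta\Per E$, and the first estimate follows.

For the second one, take $\delta=1$. The term $[m(D),1_E-a]$ is estimated by (i) and Theorem
\ref{schatten}(ii). The term $[m(D),a]$ has bounded operator norm, and by (ii) its trace norm is at
most $C\Per E\Per F$. \hfill$\Box$

\medskip

The last lemma is used only for Theorem \ref{uniform}. Its proof relies on the case $d=1$ of Theorem
\ref{bound}, which depends only on Lemmas \ref{gauss}--\ref{level}.

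\begin{lem}\label{line}
Let $0<a\le1/8$, $\Lambda=\log(1/a)$, and $Y_\pm=\pm[a,1]$. There are numbers $L_0,\Lambda_1$,
depending only on $a$, with the following property. If $L\ge L_0$ and $F\subset\R$ is a finite union
of bounded intervals with $r$ endpoints, then $\langle P_{Y_+}Q_FP_{Y_-}\rangle\le CrL\Lambda$. If,
in addition, the endpoints are more than $\Lambda_1L$ apart, then
$$
\bigl|\langle P_{Y_+}Q_FP_{Y_-}\rangle-rL\Lambda/\pi^2\bigr|\le CrL\Lambda^{2/3}.
$$
The constant $C$ is absolute.
\end{lem}

\noindent\textbf{Proof.}
Put $p=1/L$, and let $T$ have the kernel $1/(2\pi i(x-y))$ on $Y_+\times Y_-$. Then
\begin{equation}\label{ends}
P_{Y_+}Q_FP_{Y_-}=\sum_\omega\pm U_{0,\omega}TU_{0,\omega}^*,
\end{equation}
where $\omega$ runs over the endpoints of $F$.

We first compute $\langle T\rangle$. The substitution $x=e^v$, $y=-e^{v'}$ shows that $T$ has the
same singular values as $P_Ig(D)P_I$, where
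$$
|I|=\Lambda,\qquad g(\tau)=\frac1{2\cosh2\pi^2\tau},\qquad\int g^p=\frac L{\pi^2}+O(1).
$$
Jensen's inequality, applied to an orthonormal eigenbasis of $L_2(I)$, gives
$\langle T\rangle\ge\tr P_Ig^p(D)P_I=\Lambda\int g^p$.

For the upper bound, split the line into the intervals $I'\in\cD_{L/\sqrt\Lambda}$. Use
$\lambda^p\le\lambda+(\lambda(1-\lambda))^{p/2}$ and (\ref{main}) with $d=1$ and $c=L\sqrt\Lambda$.
We get $\langle P_IQ_{I'}P_I\rangle\le L\sqrt\Lambda+CL\log\Lambda$. Moreover,
$\sum_{I'}\sup_{I'}g^p\le2+\sqrt\Lambda/\pi^2$. By subadditivity, the two bounds yield
\begin{equation}\label{cauchy}
\langle T\rangle=L\Lambda/\pi^2+O(L\Lambda^{2/3}).
\end{equation}
The first assertion now follows from (\ref{ends}).

Put $b=\Lambda_1L/2$ and $\Pi=Q_{[-b,b]}$. Take the Fourier transform of the kernel of $T$ in $x$,
and integrate by parts $n$ times. The boundary terms have rank at most $2n$, and the remainder is
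bounded by $n!\,(2\pi|\xi|)^{-n}a^{-n-1}$. Therefore
$$
s_{2n+1}((1-\Pi)T)\le a^{-1}\sqrt{2b}\,e^{-n}\qquad\text{for }1\le n\le ab .
$$
The expansion $1/(x+|y|)=\sum_k(1-x)^k/(1+|y|)^{k+1}$ gives $s_{n+1}(T)\le a^{-1}e^{-an}$ for all
$n$. We use this second bound for $n\ge ab$.

Choose $\Lambda_1$ so that $e^{-a^2\Lambda_1/2}\le a$. Then choose $L_0\ge2$ so that
$(a^{-1}\sqrt{2b})^p\le2$ for $L\ge L_0$. Summing the two geometric series gives
$\langle(1-\Pi)T\rangle\le CL$. By symmetry, $\langle T-\Pi T\Pi\rangle\le CL$.

If the endpoints are more than $2b$ apart, the operators $U_{0,\omega}\Pi T\Pi U_{0,\omega}^*$ act
on disjoint frequency intervals and form an orthogonal sum. The second assertion follows from
(\ref{ends}) and (\ref{cauchy}). \hfill$\Box$

\medskip

\noindent\textbf{Proof of Theorem \ref{bound}.}
Let $J\ge0$ be the least integer with $\ell_J\ge c$. The masks telescope:
\begin{equation}\label{tele}
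H=\sum_{j=0}^JP_{\Omega^c}V_jP_\Omega+P_{\Omega^c}(M_\infty-M_{\ell_J})P_\Omega .
\end{equation}
If a cube $I$ meets $\Omega$, then $\dist(I,\Omega^c)\ge\dist(I,\partial\Omega)$. Hence Lemma
\ref{level} and (\ref{grid}) give, for arbitrary bounded measurable sets,
\begin{equation}\label{general}
\langle H\rangle\le C_dL^d\Bigl(\sum_{j=0}^J\cC(\partial A,\ell_j/c)\,\cC(Y_j,2^{-j})
+\cC(A,\ell_J/c)\,\cC(\partial B,2^{-J})\Bigr).
\end{equation}

If $L\ge c$, then $J=0$ and the bracket is bounded. If $L<c$, then $L\le\ell_j\le2c$. By regularity,
each term in the bracket is at most $C(c/\ell_j)^{d-1}(\ell_j/L)^{d-1}=C(c/L)^{d-1}$. There are at
most $3+\log_2(c/L)$ terms. This proves (\ref{main}).

Finally, $\varepsilon<\lambda<1-\varepsilon$ implies $\sqrt{\lambda(1-\lambda)}>\varepsilon$. Thus
$N_\varepsilon\le\varepsilon^{-1/L}\langle H\rangle\le e\langle H\rangle$. \hfill$\Box$

\medskip

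\noindent\textbf{Proof of Theorem \ref{widom}.}
1. We first prove a Schatten bound. Put $J=\lceil\log_2c\rceil$, and split $q_B$ according to
$$
1=\eta(z)+\sum_{j=1}^J\psi(2^{-j}z)+\bigl(1-\eta(2^{-J}z)\bigr).
$$
This gives $[Q_B,P_\Omega]=T_0+\sum_{j=1}^JT_j+T_\infty$. For $1\le j\le J$, dilation by $2^j$ turns
$T_j$ into the commutator $[m(D),1_E]$ of Lemma \ref{scale}, with $E=c2^{-j}A$ and $F=2^jB$. Here
$\Per E\Per F=c^{d-1}\Per A\Per B$. So
$$
\|T_j\|_{p_d}^{p_d}\le Cc^{d-1}\Per A\Per B .
$$

The proof of Lemma \ref{scale}, with the fixed kernel $q_B\eta\in C_c^\infty$ in place of
(\ref{div}) and no integral over $\omega$, gives $\|T_0\|_{p_d}^{p_d}=O(c^{d-1})$. After dilation by
$2^J$, the operator $T_\infty$ becomes $[(1_F-1_F*\widehat\eta)(D),1_E]$, where $E$ lies in a fixed
ball. Lemma \ref{scale}(i) and Theorem \ref{schatten}(ii) give
$\|T_\infty\|_{p_d}^{p_d}=O(c^{d-1})$. All these operators are uniformly bounded, so the same
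estimates hold with the exponent $2$.

Suppose that operators $X_j$ have kernels supported in $2^{j-1}\le|x-y|\le2^{j+1}$. Then
\begin{equation}\label{ortho}
\Bigl\|\sum_jX_j\Bigr\|_p^p\le C\sum_j\|X_j\|_p^p,\qquad1\le p\le2 .
\end{equation}
Indeed, take $\chi\in C_c^\infty(\R^d\setminus\{0\})$ equal to $1$ for $1/2\le|z|\le2$. Let $\Phi_j$
multiply a kernel by $\chi(2^{-j}(x-y))$. It is an integral of conjugations by modulations, so its
norm on the trace class is at most $\|\widehat\chi\|_{L_1}$. Thus the map
$(X_j)\mapsto\sum\Phi_jX_j$, defined on arbitrary sequences, satisfies the bound in (\ref{ortho})
for $p=1$. It does so for $p=2$ because the supports have bounded overlap. Complex interpolation
gives (\ref{ortho}).

Since $H=P_{\Omega^c}[Q_B,P_\Omega]P_\Omega$, we conclude that
\begin{equation}\label{pd}
\limsup_{c\to\infty}\frac{\|H\|_p^p}{c^{d-1}\log c}\le C_d\Per A\Per B,\qquad p\in\{p_d,2\}.
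\end{equation}

2. Let $f(t)=t(1-t)w(t)$, where $w$ is a polynomial. For arbitrary measurable $E,F$, put
$$
Z_{E,F}=w(P_EQ_FP_E)P_EQ_FP_{E^c}.
$$
These operators are uniformly bounded. For $Z=Z_{\Omega,B}$, we have
$$
\tr f(S)=\tr\bigl(Z[Q_B,P_\Omega]\bigr),\qquad\|Z\|_2\le C_w\|H\|_2 .
$$
By the Cauchy--Schwarz inequality, $T_0$ and $T_\infty$ contribute $O(c^{d-1}\sqrt{\log c})$ to the
trace.

Fix $\delta\in(0,1]$. In each $T_j$, replace $1_\Omega$ by $1_\Omega*u_{2^j\delta}$, and call the
result $T_j'$. By Lemma \ref{scale}(iii), (\ref{ortho}), and (\ref{pd}), for large $c$ this changes
the trace by at most $C_w\sqrt\delta\Per A\Per B\,c^{d-1}\log c$.

Put $s=c2^{-j}$ and $t=2^j$. Lemma \ref{scale}(ii) gives
$$
\tr(ZT_j')=c^{d-1}\iint\tr\bigl(Z_{s(A-x),\,t(B-\omega)}R_\delta(n_A(x),n_B(\omega))\bigr)
\,d\sigma_A(x)\,d\sigma_B(\omega).
$$
The integrand is bounded uniformly in $s,t$. Let $s,t\to\infty$. By Theorem \ref{bv}(iii), for
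almost every $(x,\omega)$ the projections $P_{s(A-x)}$ and $Q_{t(B-\omega)}$ converge strongly to
those of the half-spaces $\Pi_n=\{y:y\cdot n<0\}$ and $\Pi_\nu$, where $n=n_A(x)$ and
$\nu=n_B(\omega)$. Since $R_\delta$ is of trace class, the integrand tends to
$$
\Theta_\delta(n,\nu):=\tr\bigl(Z_{\Pi_n,\Pi_\nu}R_\delta(n,\nu)\bigr).
$$
For the same reason, $\Theta_\delta$ is continuous.

For any threshold, both $s$ and $t$ exceed it for all but a bounded number of the indices $j$. Let
$\mu_A,\mu_B$ be the images of $\sigma_A,\sigma_B$ under the normal maps. Dominated convergence
gives
\begin{equation}\label{univ}
\limsup_{c\to\infty}\Bigl|\frac{\tr f(S)}{c^{d-1}\log c}
-\frac1{\log2}\iint\Theta_\delta\,d\mu_A\,d\mu_B\Bigr|\le C_w\sqrt\delta\Per A\Per B .
\end{equation}

3. We identify the limit without computing $\Theta_\delta$. Comparing (\ref{univ}) with Theorem
\ref{sob}, we obtain for smooth convex bodies
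\begin{equation}\label{ident}
\Bigl|\iint\Bigl(\frac{\Theta_\delta(n,\nu)}{\log2}-\frac{|n\cdot\nu|}{4\pi^2}\int_0^1w\Bigr)
d\mu_A(n)\,d\mu_B(\nu)\Bigr|\le C_w\sqrt\delta\Per A\Per B .
\end{equation}

For a general $A$, the measure $\mu_A$ has barycenter $0$. It is not concentrated on a great
subsphere, because no directional derivative of $1_A$ vanishes identically. By Minkowski's existence
theorem, every such measure is the surface area measure of a convex body. Convex bodies can be
approximated by smooth ones, and their surface area measures then converge weakly (see \cite{Sch},
Sections 8.2, 3.4, and 4.2).

The same applies to $B$, so (\ref{ident}) holds for all our sets. Combine it with (\ref{univ}) and
let $\delta\to0$. This proves (\ref{W}) for polynomials.

4. By item 3, the measures $(c^{d-1}\log c)^{-1}\sum_\lambda\lambda(1-\lambda)\delta_\lambda$
converge weakly on $[0,1]$ to $\cW(A,B)\,dt/(4\pi^2)$. Hence (\ref{W}) holds for the function
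$f1_{\{t(1-t)\ge\tau\}}$, for each $\tau>0$.

It remains to estimate the sum of $|f(\lambda)|$ over $\lambda(1-\lambda)<\tau$. In case (a), it is
at most $C\tau^{\gamma-p_d/2}\|H\|_{p_d}^{p_d}$, and (\ref{pd}) applies. In case (b), Theorem
\ref{bound} bounds it by
$$
C\int_{\log(1/\tau)}^\infty\bigl(c^{d-1}L\log c+L^d\bigr)L^{-\gamma-1}\,dL .
$$
In both cases, divide by $c^{d-1}\log c$, let $c\to\infty$, and then let $\tau\to0$. \hfill$\Box$

\medskip

\noindent\textbf{Proof of Theorem \ref{uniform}.}
The main step is to show that
\begin{equation}\label{goal}
\langle H\rangle=\bigl(\cW(A,B)/\pi^2+o(1)\bigr)\,c^{d-1}L\log(c/L)
\qquad\text{as }L\to\infty,\ c/L\to\infty .
\end{equation}
Fix a power of two $K\ge16$. The constants $C,\kappa$ and the symbol $O$ below do not depend on $K$.
Since $B$ is regular, the factor $L^d\cC(Y_j,L/\ell_j)$ in (\ref{lev}) is at most $CL\ell_j^{d-1}$,
and similarly in (\ref{thin}). Both estimates hold in any orthonormal coordinates.

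1. We cover the boundary by boxes. Put $\delta=1/(4dK^2)$. By Vitali's theorem, there are finitely
many disjoint closed cubes $Z_i$ with the following properties. Each is centered on $\partial A$ and
has one axis along the normal $n_i$ at its center. In $Z_i$, the set $A$ is the region below the
graph of a $\delta$-Lipschitz function. The part of $\partial A$ outside the interiors of the cubes
has area less than $\delta$.

Group the levels into blocks:
$$
R_k=K^kL,\qquad W_k=M_{R_k}-M_{R_{k-1}}=\sum_{R_{k-1}<\ell_j\le R_k}V_j .
$$
Call $k$ good if $k\ge k_0$ and $R_k\le c/c_0$. The large constants $k_0,c_0$ depend on $K$ and are
specified below. The number of good indices is $\log(c/L)/\log K+O_K(1)$. The terms of (\ref{tele})
outside the good blocks contribute $O_K(c^{d-1}L)$ to $\langle H\rangle$.

Let $k$ be good and $R=R_k$. Pack the base of each $cZ_i$ with a grid of $(d-1)$-dimensional cubes
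$\Gamma$ of side $KR$, discarding incomplete cubes. Let $y_\Gamma$ be the height of
$\partial\Omega$ above the center of $\Gamma$. Over $\Gamma$, the height of $\partial\Omega$ differs
from $y_\Gamma$ by at most $R/(4K)$. Put
$$
X_\Gamma=\Gamma\times[y_\Gamma-R,y_\Gamma+R],\qquad
X_\Gamma^\pm=\Gamma\times\bigl(y_\Gamma\pm[2R/K,R]\bigr).
$$
For large $c_0$, we have $X_\Gamma\subset cZ_i$, $X_\Gamma^-\subset\Omega$, and
$X_\Gamma^+\subset\Omega^c$. The vertical distance from a point of $X_\Gamma^\pm$ to
$\partial\Omega$ lies between $\frac74R_{k-1}$ and $\frac54R_k$. Hence all the sets $X_\Gamma^\pm$,
for all good $k$, are disjoint up to null sets.

Let $\Sigma$ be the part of $\partial\Omega$ outside the interiors of the boxes $X_\Gamma$. It
consists of the part not covered by the $cZ_i$, the graphs over the discarded rims, and the graphs
over the sets $\partial\Gamma$. For large $c_0$, it follows that
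\begin{equation}\label{rest}
\ell^{d-1}\cC(\Sigma,\ell)\le Cc^{d-1}/K\qquad\text{for }\ell\le R .
\end{equation}
Put $n_\Gamma=n_i$ and $G(n)=\int|n\cdot n_B|\,d\sigma_B$. Since $G$ is Lipschitz, we also have
\begin{equation}\label{riem}
\sum_\Gamma|\Gamma|\le Cc^{d-1},\qquad
\sum_\Gamma|\Gamma|\,G(n_\Gamma)=c^{d-1}\bigl(\cW(A,B)+O(1/K)\bigr).
\end{equation}

2. We decouple the boxes. We claim that
\begin{equation}\label{dec}
\Bigl\langle P_{\Omega^c}W_kP_\Omega-\sum_\Gamma P_{X_\Gamma^+}W_kP_{X_\Gamma^-}\Bigr\rangle
\le Cc^{d-1}L .
\end{equation}
Let $X=X_\Gamma\setminus(X_\Gamma^+\cup X_\Gamma^-)$. By (\ref{thin}) with $\ell=R/K$, we have
$\langle W_kP_X\rangle=\langle P_XW_k\rangle\le CL|\Gamma|$. So in (\ref{dec}) we may replace
$X_\Gamma^+$ by $X_\Gamma\setminus\Omega$ and $X_\Gamma^-$ by $X_\Gamma\cap\Omega$. The difference is
then the sum, over the levels of the block, of
$$
E_j=P_{\Omega^c}V_jP_{\Omega\setminus\bigcup X_\Gamma}
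+\sum_\Gamma P_{\Omega^c\setminus X_\Gamma}V_jP_{\Omega\cap X_\Gamma}.
$$

These operators connect only points $y\in\Omega$ and $x\in\Omega^c$ that do not lie in a common box.
The segment $[x,y]$ meets $\partial\Omega$, so $\dist(y,\partial\Omega)\le|x-y|$. If $|x-y|<R/2$,
then the segment either meets $\Sigma$ or leaves a box through a lateral face. In both cases,
$\dist(y,\Sigma)\le C|x-y|$. Consequently, each weight that (\ref{lev}) assigns to a cube
$I\in\cD_{\ell_j}$ in one of these terms is at most
$$
Ce^{-\kappa\dist(I,\Sigma)^2/\ell_j^2}
+Ce^{-\kappa R^2/\ell_j^2}e^{-\kappa\dist(I,\partial\Omega)^2/\ell_j^2}.
$$
Each such cube meets a bounded number of boxes. By (\ref{grid}) and (\ref{rest}),
$$
\langle E_j\rangle\le Cc^{d-1}L\bigl(K^{-1}+e^{-\kappa R^2/\ell_j^2}\bigr).
$$
Summing over the $\log_2K$ levels of the block proves (\ref{dec}).

3. We reduce one box to one dimension. Take coordinates $(x',x_d)$ in which
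$X_\Gamma^\pm=X^\pm=\Gamma\times Y_\pm$, with $Y_\pm=\pm[2R/K,R]$. Let $m$ run over the lattice
$KR\,\mathbb{Z}^{d-1}\times\{0\}$. By (\ref{lev}),
\begin{gather*}
\langle P_{X^+}M_{R/K}P_{X^-}\rangle
\le CL|\Gamma|\sum_{\ell_j\le R/K}e^{-\kappa R^2/(K\ell_j)^2}\le CL|\Gamma|,\\
\sum_{m\ne0}\langle P_{X^++m}M_RP_{X^-}\rangle
\le CL\sum_{\ell_j\le R}\ell_j^{d-1}(KR/\ell_j)^{d-2}\le CL|\Gamma| .
\end{gather*}
The first line uses the gap between $X^+$ and $X^-$. In the second line, the weights decay in a
Gaussian manner with the distance from $\partial\Gamma\times\{0\}$ and with the distance to
$X^++m$.

Let $q$ be the convolution kernel of $M_R$, and let $\beta\in\R^{d-1}\times\{0\}$. Up to an error
$O(L|\Gamma|)$ in $\langle\cdot\rangle$, we may therefore replace $P_{X^+}W_kP_{X^-}$ by the operator
with kernel
$$
\sum_me^{-2\pi i\beta\cdot m}q(x+m-y),\qquad x\in X^+,\ y\in X^- .
$$
By the Poisson summation formula, this operator is the orthogonal sum of the one-dimensional
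operators $P_{Y_+}b_R(\xi',D)P_{Y_-}$ over $\xi'\in\beta+(KR)^{-1}\mathbb{Z}^{d-1}$. Averaging over
$\beta$ gives
$$
\langle P_{X^+}W_kP_{X^-}\rangle
=|\Gamma|\Bigl(\int\langle P_{Y_+}b_R(\xi',D)P_{Y_-}\rangle\,d\xi'+O(L)\Bigr).
$$

Put $h=L/R$. Lemma \ref{cell} in dimension one, Lemma \ref{gauss}, and (\ref{grid}) give
$$
\int\langle(1_B-b_R)(\xi',D)P_{Y_-}\rangle\,d\xi'
\le17L\,h^{d-1}\sum_{I'\in\cD_h}\sup_{I'}|1_B-b_R|^{1/L}\le CL .
$$
So we may replace $b_R(\xi',D)$ by $Q_{B(\xi')}$, where $B(\xi')$ is the slice of $B$ over $\xi'$.

4. We add up the slices. By Theorem \ref{bv}(iv), almost every slice has a finite number $r(\xi')$
of endpoints, and $\int r=G(n_\Gamma)$. Dilate by $R$ and apply Lemma \ref{line} with $a=2/K$. Its
separation hypothesis says that the endpoints of $B(\xi')$ are more than $\Lambda_1K^{-k}$ apart.

There are only finitely many directions $n_i$. So we can choose $k_0$ such that, for $k\ge k_0$, the
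integral of $r$ over the slices that violate this hypothesis is at most $1/K$. For $L\ge L_0$, we
obtain
$$
\langle P_{X_\Gamma^+}W_kP_{X_\Gamma^-}\rangle
=L|\Gamma|\bigl(\pi^{-2}G(n_\Gamma)\log K+O((\log K)^{2/3})\bigr).
$$
By item 1, these operators form an orthogonal sum over all $\Gamma$ and all good $k$. Together with
(\ref{riem}) and (\ref{dec}), this gives
$$
\limsup\Bigl|\frac{\langle H\rangle}{c^{d-1}L\log(c/L)}-\frac{\cW(A,B)}{\pi^2}\Bigr|
\le C(\log K)^{-1/3}.
$$
Letting $K\to\infty$ proves (\ref{goal}).

5. It suffices to prove the theorem along sequences with $c/L\to\infty$ on which $\varepsilon$
converges. If the limit is positive, the result follows from Theorem \ref{widom} and the monotonicity
of $N_\varepsilon$.

Let $\varepsilon\to0$. Place the mass $(c^{d-1}L\log(c/L))^{-1}$ at each of the points
$y_n=L^{-1}\log(1/s_n(H))\ge0$. By (\ref{goal}) with $L/\theta$ in place of $L$, the Laplace
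transform of this measure at any $\theta>0$ tends to $\cW(A,B)/(\pi^2\theta)$. By the continuity
theorem for Laplace transforms (\cite{F}, Section XIII.1), the mass of $[0,y]$ tends to
$y\,\cW(A,B)/\pi^2$ for each $y>0$.

The number $N_\varepsilon$ counts the singular values with $s_n^2>\varepsilon(1-\varepsilon)$, that
is, with $y_n<1/2+o(1)$. Since $\log((1-\varepsilon)/\varepsilon)\sim L$, the theorem follows.
\hfill$\Box$

\section{Discussion}\label{disc}

The Gaussian shape of the masks is what makes the constants in Lemma \ref{level} independent of $L$.
The $L$-th root of a tail $e^{-\pi Lx^2}$ is a fixed summable function, and this holds in space and
in frequency at once. A compactly supported mask cannot have this property in frequency.

Estimate (\ref{general}) needs no regularity, so it also covers fractal boundaries. Suppose that
$\cC(\partial A,r)\le Cr^{-\alpha}$ and $\cC(\partial B,r)\le Cr^{-\beta}$ for $r\le1$. Then, for
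$L\le c$, it gives
$$
N_\varepsilon\le CL^d(c/L)^{\max\{\alpha,\beta\}},
$$
with an extra factor $\log(2+c/L)$ when $\alpha=\beta$.

The hypothesis on the sets in Theorem \ref{widom}(a) cannot be weakened.

\begin{teo}
If $A$ or $B$ has infinite perimeter, then $\tr(S-S^2)/(c^{d-1}\log c)\to\infty$ as $c\to\infty$.
\end{teo}

\noindent\textbf{Proof.}
By symmetry, assume that $\Per B=\infty$. Put $\varphi_E(h)=|E\triangle(E+h)|$. The function
$\varphi_A$ is subadditive and equals $2|A|$ for large $|h|$. Hence
$\varphi_A(h)\ge\kappa\min\{|h|,1\}$ for some $\kappa>0$, and
$$
\tr(S-S^2)=\frac{c^d}2\int|q_B(z)|^2\varphi_A(z/c)\,dz
\ge\frac\kappa2\,c^{d-1}\int|q_B(z)|^2\min\{|z|,c\}\,dz .
$$
Plancherel's identity gives
$\varphi_B(e_i/t)\le4\pi^2\int|q_B(z)|^2\min\{1,|z|^2/t^2\}\,dz$. Integrating in $t$, we obtain
$$
\int_1^c\varphi_B(e_i/t)\,dt\le8\pi^2\int|q_B(z)|^2\min\{|z|,c\}\,dz .
$$
Some derivative $\partial_i1_B$ is not a finite measure. For this $i$, we have
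$t\varphi_B(e_i/t)\to\infty$, and the claim follows. \hfill$\Box$

\medskip

The entropy function dominates $t(1-t)$. Therefore, for $d\ge2$, the entanglement entropy is
$O(c^{d-1}\log c)$ if and only if both sets have finite perimeter. In that case it is asymptotic to
$\cW(A,B)\,c^{d-1}\log c/12$.

Two questions are left open. We do not know whether Theorem \ref{uniform} holds for all pairs of
regular sets, since our proof needs one boundary to be locally flat. We also do not find the exact
asymptotics when $L$ is comparable to $c$. In that range Theorem \ref{bound} gives only
$N_\varepsilon=O(c^d)$.

\end{document}
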